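\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\kk}{\mathfrak k}
\newcommand{\n}{\mathfrak n}
\newcommand{\uu}{\mathfrak u}
\newcommand{\bb}{\mathfrak b}
\newcommand{\q}{\mathfrak q}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\sG}{\mathsf G}
\newcommand{\sK}{\mathsf K}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\IC}{\mathrm{IC}}
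\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{od}}
\newcommand{\triv}{\mathbf 1}
\newcommand{\bs}{\backslash}
\newcommand{\hf}{\tfrac12}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[The $\Sp$-distinguished smooth dual]{The $\Sp$-distinguished smooth dual of the quasi-split unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
Let $E/F$ be a quadratic extension of $p$-adic fields. We determine the module of test functions on $\Sp_{2n}(F)\bs U_{2n}(E/F)$, completed at any cuspidal support, in terms of the geometry of Langlands parameters. This gives a necessary and sufficient condition, expressed by perverse sheaves, for an arbitrary irreducible representation of $U_{2n}$ to be $\Sp_{2n}(F)$-distinguished. Every irreducible component of a certain commuting variety yields a distinguished representation. When the cuspidal support contains no half-integral twist of a $\GL(F)$-distinguished representation, we prove that there are no others, and that distinction is decided by the rank of an explicit matrix.
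\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a reductive $p$-adic group $G$ and a closed unimodular subgroup $H$, a smooth representation $\pi$ of $G$ is said to be $H$-distinguished if $\Hom_H(\pi,\C)\ne0$. The irreducible distinguished representations are the contragredients of the irreducible quotients of $C_c^\infty(H\bs G)$. When $H\bs G$ is spherical, the relative Langlands program \cite{SV,BZSV} predicts that this module can be read off from the dual group.

Here $G$ is the quasi-split unitary group $G_n=U_{2n}(E/F)$ attached to a quadratic extension of $p$-adic fields, and $H$ is $H_n=\Sp_{2n}(F)$. Dijols and Prasad \cite{DP} showed that cuspidal representations are never distinguished, settled the case $n=2$, and proposed an answer for $L$-packets of Arthur type. Mitra and Offen \cite{MO} ruled out large classes of tempered representations. They also analyzed base change fibers of ladder representations and certain standard modules, with the classification of the distinguished smooth dual as the eventual goal. Morimoto \cite{Mor} showed that certain Langlands quotients are distinguished.

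For general $n$ these results concern particular families. The obstacle to going further is that the geometric lemma detects invariant forms on induced representations without telling which irreducible subquotients carry them. We get past it by determining the module $\cS_n=C_c^\infty(H_n\bs G_n)$ itself.

Some terminology is needed for the statements. Put $\nu=|\det|_E$, and put $\rho^*=\bar\rho^\vee$ for a representation $\rho$ of $\GL_d(E)$. A \emph{line} is a set $\{\nu^k\rho,\nu^k\rho^*:k\in\Z\}$ with $\rho$ irreducible cuspidal. It is \emph{special} if $\nu^x\rho$ is $\GL_d(F)$-distinguished for some $x\in\hf\Z$. A multi-set $\m$ of Zelevinsky segments is \emph{even} if $\m^*=\m$, all its segments have even length, and every segment $\Delta=\Delta^*$ off the special lines has even multiplicity. For such $\m$ write
\[
\m=\sum_{i=1}^t(\Delta_i+\Delta_i^*)+\m_0,\qquad \exp(\Delta_1)\le\dots\le\exp(\Delta_t)\le0,
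\]
where $\m_0$ collects the segments with $\Delta=\Delta^*$. Let $\rho_1,\dots,\rho_r$ be the members of the support of $\m_0$ of positive exponent, listed by decreasing exponent, and let $\pi_0$ be the Langlands quotient of $\rho_1\times\dots\times\rho_r\rtimes\triv_0$. We denote by $\pi(\m)$ the unique irreducible quotient of
\[
Z(\Delta_1)\times\dots\times Z(\Delta_t)\rtimes\pi_0 .
\]
This is the Langlands classification transported by Aubert duality, so $\pi(\m)$ determines $\m$.

To $\m$ we attach a complex vector space $N$, graded by cuspidal representations, and an operator $z$ of degree $2$. Here an operator has degree $d$ if it maps $N_\rho$ to $N_{\nu^d\rho}$. Each segment $\{\rho,\dots,\nu^{2k-1}\rho\}$ contributes a Jordan block of size $k$, in degrees $\nu^{1/2}\rho,\nu^{5/2}\rho,\dots$. There is a non-degenerate form on $N$ for which $z$ is self-adjoint, which pairs $N_\rho$ with $N_{\rho^*}$, and which is symmetric on special lines and alternating on the others. Let $\p_d$ and $\kk_d$ be the self-adjoint and the skew-adjoint operators of degree $d$, and let $\sK$ be the group of graded isometries. Set
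\[
\fC=\{(z',a)\in\p_2\times\kk_{-1}:az'=z'a\},\qquad \fC_\m=\{(z',a)\in\fC:z'\in\sK\cdot z\}.
\]
Next let $V=N\oplus N$, with the degrees of the two summands twisted by $\nu^{-1/2}$ and $\nu^{1/2}$, and with the form $\langle(u,v),(u',v')\rangle=(u,v')-(v,u')$. Let $\sG$ be its group of graded isometries and $\g_d$ the space of skew-adjoint operators of degree $d$. The operators
\[
y_{z'}(u,v)=(z'v,u),\qquad z'\in\p_2,
\]
form an affine subspace $\sZ$ of the Vogan variety $\g_1$. Let $\cO_\m=\sG\cdot y_z$ and
\[
\F=\varpi_!\C,\qquad\text{where }\ \varpi:T=\sG\times^{\sK}\sZ\to\g_1\ \text{ is the action map.}
\]

\begin{definition}
An even multi-set $\m$ is
\begin{itemize}
\item \emph{saturated} if there is $a\in\kk_{-1}$ commuting with $z$ such that every $c\in\p_{-2}$ commuting with $z$ equals $ba+(ba)^*$ for some operator $b$ of degree $-1$ commuting with $z$;
\item \emph{open} if $\fC_\m$ has non-empty interior in $\fC$;
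\item \emph{essential} if some morphism from $\F$ to a shift of $\IC(\cO_\m)$ is non-zero on perverse cohomology.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm class}
An irreducible representation of $U_{2n}$ is $\Sp_{2n}(F)$-distinguished if and only if it is $\pi(\m)$ for an essential even multi-set $\m$.
\end{theorem}

\begin{theorem}\label{thm expl}
For every even multi-set,
\[
\text{saturated}\ \Longrightarrow\ \text{open}\ \Longrightarrow\ \text{essential}.
\]
If no segment lies on a special line, the three conditions are equivalent.
\end{theorem}

No unitarity or regularity is assumed. Each of the three conditions holds if and only if it holds on every line. Thus distinction can be tested one line at a time, and it depends on $E/F$ and on the cuspidal representations only through their duality and through which lines are special. The operators of degree $-1$ (resp. $-2$) that commute with $z$ have a basis indexed by the pairs of linked segments whose beginnings differ by an odd (resp. even) integer. Saturation is therefore a condition on the generic rank of a matrix written down directly from $\m$.

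Both theorems rest on the following description of $\cS_n$, in which representations are regarded as modules over graded Hecke algebras (see \S\ref{ss equiv}).

\begin{theorem}\label{thm spec}
The completion of $\cS_n$ at a cuspidal support vanishes unless that support is given by the degrees of a space $V=N\oplus N$ as above. In that case it is isomorphic to the completed $\sK$-equivariant Borel--Moore homology of the variety of pairs consisting of $z'\in\p_2$ and, for each line, a $y_{z'}$-stable complete graded isotropic flag in the corresponding part of $V$.
\end{theorem}

\begin{example}
Let $\rho\cong\rho^*$ be cuspidal and not $\GL(F)$-distinguished, let $q$ be even, and let $\m=p[-\frac32,-\hf]_\rho+q[-\hf,\hf]_\rho+p[\hf,\frac32]_\rho$. Then $z=0$, the operator $a$ amounts to a map $\C^p\to\C^q$, and the operators $ba+(ba)^*$ are the alternating forms on $\C^p$ that vanish on its kernel. Hence $\pi(\m)$ is distinguished if and only if $p\le q+1$.
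\end{example}

\begin{remark}
On special lines Theorem \ref{thm class} holds as stated, but we have not reduced it to linear algebra. There an open multi-set need not be saturated (Example \ref{ex special}), and we do not know whether every essential multi-set is open.
\end{remark}

The closest earlier work concerns the split form $\Sp_{2n}\bs\GL_{2n}$. For that space Mitra, Offen and Sayag \cite{MOS} showed that distinction forces segments of even length. Shtotland \cite{Sh} identified the Iwahori-invariant test functions with a module built from the dual Hamiltonian space by equivariant $K$-theory, and used it to reprove a condition on distinguished representations. Theorem \ref{thm spec} is a counterpart of his isomorphism for the unitary form and for all Bernstein blocks. Generic surjectivity conditions resembling saturation appear in the work of Lapid and M\'inguez \cite{LM} on parabolic induction. Our parity arguments follow \cite{Ka,JMW}, and the matrix model of \S\ref{s nec} is a variant of Zelevinsky's \cite{Ze}.

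The paper is organized as follows. After \S\ref{s not} and \S\ref{s pre}, we derive in \S\ref{s geo} a recursion for the Jacquet modules of $\cS_n$. In \S\ref{s rig} we show that this recursion has at most one solution. In \S\ref{s spec} we check that the Borel--Moore homology solves it, which proves Theorem \ref{thm spec}. Theorem \ref{thm class} and the two implications in Theorem \ref{thm expl} are proved in \S\ref{s quot}. The converse is proved in \S\ref{s nec}. It uses \S\ref{s poset}, which consists of linear algebra and can be read on its own.

\section{Notation}\label{s not}

\subsection{Lines and supports}
Write a cuspidal representation as $\nu^x\rho$ with $\rho$ unitary and $x$ real. If $\rho\cong\rho^*$, give it the coordinate $x$. For each pair $\rho\not\cong\rho^*$, give $\nu^x\rho$ and $\nu^x\rho^*$ the coordinates $x+\sqrt{-1}$ and $x-\sqrt{-1}$. Every line is thereby identified with a set $\pm\tau+\Z$, on which $*$ is negation.

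A \emph{support} is a multi-set $\chi=\sum_i(\rho_i+\rho_i^*)$ of cuspidal representations. It stands for the cuspidal support of $\rho_1\times\rho_2\times\dots\rtimes\triv_0$. Every distinguished irreducible representation has a cuspidal support of this form, and distinction is preserved by the contragredient \cite[\S\S3.3--3.4]{MO}. So the distinguished irreducible representations are the irreducible quotients of $\cS_n$. We write $\chi(N)$ for the multi-set of degrees of $N\oplus N$. It determines $N$.

\subsection{Orbits}
Put $\V=[\g_1/\sG]$ and $\cZ=[\p_2/\sK]$. In both spaces an orbit is determined by its graded Jordan type, and the image of $\varpi$ is the union of the $\cO_\m$ with $\m$ even.

\begin{lemma}\label{lem orb}
The non-empty fibers of $\varpi$ are affine spaces. The orbit $\cO_\m$ meets $\sZ$ cleanly, and the intersection of their conormal bundles is $\fC_\m$.
\end{lemma}
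\begin{proof}
An operator commuting with $y=y_z$ is uniquely $a+cy$, where $a$ and $c$ commute with $z$. It lies in $\g_{-1}$ if and only if $a\in\kk_{-1}$ and $c\in\p_{-2}$, and its trace pairing with the tangent vector $\zeta\in\p_2$ to $\sZ$ is $\tr(c\zeta)$. This gives the second assertion. In degree $0$, the operators $cy$ connect only non-isomorphic Jordan blocks, so they lie in the radical. Hence the involution $a+cy\mapsto a-cy$ of $\sG_y$ is trivial modulo the unipotent radical $U_y$. Its fixed group is $\sK_z$, so $\varpi^{-1}(y)=\sG_y/\sK_z=U_y/(U_y\cap\sK)$.
\end{proof}

Let $\cO=\cO_\m$, let $U$ be the complement of $\overline{\cO}\setminus\cO$, and let $f$ be the dimension of the fibers over $\cO$. By the lemma, restriction to $\cO$ is a morphism
\begin{equation}\label{eq alpha}
\alpha:\F|_U\to\C_{\cO}[-2f].
\end{equation}

\section{Preliminaries}\label{s pre}

\subsection{Graded Hecke algebras}
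Let $\Lambda$ be a line containing $2m$ members of $\chi$. Put $\kappa=1$ if $\Lambda$ is special and $\kappa=0$ otherwise. Consider the algebra generated by $\C[x_1,\dots,x_m]$ and the signed permutation group $\langle s_1,\dots,s_m\rangle$, subject to
\[
x_is_i-s_ix_{i+1}=1\quad(i<m),\qquad x_ms_m+s_mx_m=\kappa,
\]
where $s_i$ commutes with the variables it fixes. Let $\HH=\HH_\chi$ be the tensor product of these algebras over all lines, completed at the central character $\chi$. Once $\Lambda$ is fixed, the symbols $m,x_i,s_i$ and the weights refer to its factor. We let $\HH'$ and $\HH''$ be the parabolic subalgebras obtained by omitting $s_1$, respectively $s_1$ and $s_2$. Weight spaces are generalized ones. The following facts are standard.
\begin{enumerate}
\item[(W1)] For $i<m$ the element $\tau_i=s_i(x_i-x_{i+1})-1$ maps the $\lambda$-weight space to the $s_i\lambda$-weight space, and $\tau_i^2=1-(x_i-x_{i+1})^2$. So it is bijective if $\lambda_i-\lambda_{i+1}\neq\pm1$. Likewise the weight spaces of $\lambda$ and $s_m\lambda$ are isomorphic unless $\kappa=1$ and $\lambda_m=\pm\hf$.
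\item[(W2)] If $\lambda$ contains $r$ disjoint pairs of equal adjacent entries, then the length of the $\lambda$-weight space of a module of finite length is divisible by $2^r$.
\item[(W3)] If $x_1$ acts by $\hf$, then the $\hf-x_i$ act as the Jucys--Murphy elements. In particular $x_2=\hf-s_1$, and no weight begins with $(\hf,\frac32,\hf)$.
\end{enumerate}

\subsection{Passage to Hecke algebras}\label{ss equiv}
The representations of $G_n$ of finite length with support $\chi$ form a category equivalent to that of finite dimensional $\HH_\chi$-modules. The same holds for Levi subgroups and parabolic subalgebras. These equivalences carry parabolic induction to induction of modules, and hence the Jacquet functor $\bar r$ of the opposite parabolic to restriction. Twisting a cuspidal representation by $\nu^x$ translates the corresponding variable by $x$. This is \cite[Theorem B]{So1}, with the algebras as computed in \cite{He} from the reducibility points in \cite{Go}. The reduction theorem of \cite{Lu1} separates the lines, and allows us to use the algebra above in place of one of type $A$ when $2\tau\notin\Z$. By passing to the limit, the equivalences apply to completions of finitely generated representations.

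\subsection{Geometric realization}\label{ss geom}
Let $V$ be a graded space with a form as in the introduction, whose degrees are $\chi$. Let $\cL$ be the direct image on $\V$ of the constant sheaf on the variety of pairs consisting of $y\in\g_1$ and, for each line, a $y$-stable complete graded isotropic flag. For a complex $\K$ on $\V$ put
\[
h(\K)=\prod_i\Ext^i(\K,\cL).
\]
We use the following results.
\begin{enumerate}
\item[(G1)] We have $h(\cL)\cong\HH_\chi$, compatibly with induction from Levi subgroups. The weight $\lambda$ corresponds to flags whose successive quotients have degrees $\lambda_1,\lambda_2,\dots$. The simple modules correspond to the simple summands $P$ of $\cL$, and $h(P)$ is the projective cover \cite{Lu2}, \cite[Theorems A and B]{So2}.
\item[(G2)] Each $\IC(\cO)$ is a summand of $\cL$ up to shift; let $L(\cO)$ be its simple module. This parametrization is compatible with the Langlands classification \cite{AMS,So2}. Our normalization is Aubert dual to the usual one, since the constant sheaf occurs in the decreasing weight. Thus $L(\cO_\m)$ corresponds to $\pi(\m)$.
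\item[(G3)] The stalks and costalks of $\cL$ lie in even degrees \cite{DLP}. The parabolic restrictions of $\cL$ are sums of shifts of summands of the corresponding complexes for the Levi subgroups. The summands of $\cL$ generate a direct factor of the derived category \cite{Lu3,LY}.
\end{enumerate}

Two consequences will be needed. First, suppose that $\K$ has cohomology sheaves only in even degrees. By (G3) and induction on the number of orbits, $h(\K)$ lies in even degrees. So for a closed substack $Y$ with complement $U$ the sequence
\begin{equation}\label{eq parity}
0\to h(\K_Y)\to h(\K)\to h(\K_U)\to0
\end{equation}
is exact, where subscripts denote restriction followed by extension by zero. In particular $h(\C_\cO)$ is a quotient of $h(\IC(\cO))$, and its only simple quotient is $L(\cO)$.

Second, $h$ carries parabolic induction of complexes to induction of modules. Indeed, $\Ext(\operatorname{Ind}\K,\cL)=\Ext(\K,\operatorname{Res}\cL)$. If $\cL_1$ is the complex for the Levi subgroup and $\HH_1=h(\cL_1)$, then composition $\Ext(\cL_1,P)\otimes_{\HH_1}\Ext(\K,\cL_1)\to\Ext(\K,P)$ is bijective after completion for $P=\cL_1$. By (G3) it is so for $P=\operatorname{Res}\cL$.

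\subsection{Microlocal functors}
We refer to \cite{KS} for the following. The microlocalization $\mu_Y$ along a complex submanifold $Y$, and the vanishing cycle functor $\phi_a=R\Gamma_{\re a\ge0}(\cdot)|_{a=0}$, are exact for the perverse $t$-structure up to a shift. If $\K$ is equivariant, then $\mu_Y\K$ is supported on covectors conormal to the orbits. If $Y$ is a point, then $R\Gamma_c(\mu_Y\K)$ is a shift of the stalk of $\K$.

\section{A recursion from the geometric lemma}\label{s geo}

\begin{definition}
A family of finitely generated $\HH_\chi$-modules $\M_\chi$, indexed by all supports, is \emph{recursive} if $\M_\emptyset=\C$ and the following hold for each $\chi$ and each line $\Lambda$ meeting $\chi$.
\begin{enumerate}
\item[(R1)] There is an exact sequence of $\HH'$-modules $0\to\cN\to\M_\chi\to\M^-\to0$, where
\[
\cN=\bigoplus_{\lambda\in\Lambda}\HH'\otimes_{\HH''}\bigl(\C[[x-\lambda]]\,\widehat\otimes\,\M_{\chi-\{\pm\lambda,\pm(\lambda-1)\}}\bigr),\qquad x_1=x,\quad x_2=x-1 .
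\]
If $\Lambda$ is special then $\M^-=\M_{\chi-\{\pm1/2\}}$ with $x_1=\hf$, and otherwise $\M^-=0$. A term whose index is undefined is zero.
\item[(R2)] If $\Lambda$ is not special, the part of $\chi$ on $\Lambda$ is $\{\pm1,0,0\}$, and $\M_\chi\ne0$, then $\M_\chi$ has a non-zero quotient without the weight $(1,0)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop padic}
The completions of the $\cS_n$ form a recursive family.
\end{proposition}
\begin{proof}
Let $\omega$ be the symplectic form on $F^{2n}$, extended bilinearly to $E^{2n}$, so that $G_n$ preserves $\omega(\bar u,v)$. Let $P=MU$ be a parabolic subgroup with $M=\GL_d(E)\times G_{n-d}$. The double cosets of $H_n$ and $P$ are the $H_n$-orbits of isotropic subspaces $X$ of dimension $d$. By Witt's theorem they are classified by the dimensions of $X_0=X\cap\bar X$ and of the radical $X_1\supseteq X_0$ of $\omega|_X$. Let $P_X$ and $U_X$ be the stabilizers in $P$ and $U$ of a point of the corresponding $P$-orbit. Integration over $U_X\bs U$ shows that this orbit contributes to the Jacquet module $r_P(\cS_n)$ the unnormalized compact induction of $\delta_P^{1/2}\delta_{U_X}^{-1}$ from the image $\bar P_X$ of $P_X$ in $M$. Here $\delta_{U_X}$ is the modulus of conjugation on $U_X$. We retain only the part that is cuspidal for $\GL_d(E)$.

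If $0\ne X_0\ne X$, the unipotent radical of the stabilizer of $X_0$ in $H_n$ shows that $\bar P_X$ contains the unipotent radical of a proper parabolic subgroup of $\GL_d(E)$. If $X_0=0$, embed $X$ coisotropically in an $\omega$-non-degenerate space $X'$ that is $\omega$-orthogonal to $\bar X'$, so that $\Sp(X')\subseteq H_n$. The stabilizer of $X$ in $\Sp(X')$ gives the same conclusion when $0\neq X_1\ne X$. When $X_1=0$ it shows that $\bar P_X\supseteq\Sp_d(E)$, and no cuspidal representation is distinguished by this group \cite{HR}. Two orbits remain.

On the closed orbit $X=\bar X$ we have $\bar P_X=\GL_d(F)\times H_{n-d}$, and the character is $|\det|_F^{(2n-d)-(2n-d+1)}$. So $r_P(\cS_n)$ has the quotient
\begin{equation}\label{eq closed}
\nu^{-1/2}C_c^\infty(\GL_d(F)\bs\GL_d(E))\otimes\cS_{n-d}.
\end{equation}
The cuspidal part of $C_c^\infty(\GL_d(F)\bs\GL_d(E))$ is semisimple, since $F^\times\bs E^\times$ is compact. It contains each distinguished cuspidal representation once \cite{Fl}.

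On the orbit $X_0=0$, $X_1=X$, let $P'\subseteq G_{n-d}$ be the stabilizer of the image of $\bar X$ in $X^\perp/X$. Then $\bar P_X$ consists of the pairs $(g,p)$ such that $p\in P'$ has Levi component in $\{\bar g\}\times H_{n-2d}$. The unipotent radical of the stabilizer of $X+\bar X$ in $H_n$ has modulus $\nu^{2n-2d+1}$. Its quotient by $U_X$ is the unipotent radical of $P'$, with modulus $\nu^{2n-3d}$. The character is therefore $\nu^{n-d/2}\nu^{-d-1}=\nu^{-1}\delta_{P'}^{1/2}$. So this orbit contributes the normalized induction, along $P'$, of $\mathcal R\otimes\cS_{n-2d}$, where $\mathcal R$ is induced to $\GL_d(E)^2$ from the character $\nu^{-1}$ of $\{(g,\bar g)\}$. The non-zero completions of $\mathcal R$ at cuspidal points are the formal families $(\nu^x\rho)^*\otimes\nu^{x-1}\rho$.

By induction, the Bernstein components of $\cS_n$ are finitely generated. Passing from $r_P$ to $\bar r$ replaces a representation $\rho$ of $\GL_d(E)$ by $\rho^*$. Completion now gives (R1).

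In (R2), let $\rho$ be the cuspidal representation with coordinate $0$. The discrete series representation $\delta$ of the segment $[-\hf,\hf]_\rho$ is $\GL(F)$-distinguished \cite{Ma}. By (R1) there is a distinguished irreducible $\pi'$ with support $\chi-\{\pm1,0,0\}$. By \eqref{eq closed}, $\cS_n$ maps non-trivially to $\nu^{-1/2}\delta\rtimes\pi'$, whose weights on $\Lambda$ are $(0,\pm1)$ and $(-1,0)$.
\end{proof}

\section{Rigidity of the recursion}\label{s rig}

\subsection{The generic fiber}
Let $\chi=\chi(N)$. On each line list the degrees of $N$ as $\pm\xi_1^0,\dots,\pm\xi_k^0$, together with one more $0$ if $m$ is odd. Let $\tilde R$ be the ring of power series in the variables $\xi_i-\xi_i^0$ of all the lines. Let $R$ be the subring fixed by the signed permutations that fix $\xi^0$. Both are regular local rings; denote their fraction fields by $\tilde Q$ and $Q$. We call the elements $\pm\xi_i$ \emph{roots}.

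The center of $\HH_\chi$ maps to $R$, by evaluation at the numbers $\xi_i\pm\hf$, together with $\hf$ if $m$ is odd. This map is onto, because it sends each even power sum to twice the corresponding power sum of the $\xi_i$, plus lower terms.

\begin{lemma}\label{lem generic}
Let $(\M_\chi)$ be recursive. Then $\M=\M_\chi$ is non-zero if and only if $\chi=\chi(N)$ for some $N$. In that case the following hold.
\begin{enumerate}
\item $\M$ is a torsion-free $R$-module.
\item The weights of $\M\otimes_R\tilde Q$ have multiplicity one. On each line they are the shuffles of $k$ words $(\xi+\hf,\pm(\xi-\hf))$, one for each $i$ with $\xi\in\{\pm\xi_i\}$, and of the letter $\hf$ if $m$ is odd.
\item $\M\otimes_RQ$ is absolutely irreducible and does not depend on the family. Each eigenspace of $x_1$ in $\M\otimes_R\tilde Q$ is absolutely irreducible over $\HH'$.
\item If $m\ge2$, then $\cN$ generates $\M$.
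\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $\chi$. The first assertion follows from (R1), and so does (1) when $m=1$. Let $m\ge2$. By induction $\cN$ is a torsion-free $R$-module and $\M^-$ is an $R$-module. If a central element $r$ maps to $0$ in $R$, then $r\M$ lies in $\cN$ and is killed by $x_1-\hf$. Hence $r\M=0$, and $R$ acts on $\M$. The torsion submodule meets $\cN$ trivially, so it embeds in $\M^-$. By (W3) it is killed by $(x_2+\hf)(x_2-\frac32)$, which is injective on $\M^-$ by induction. This proves (1).

The weights of a module induced from $\HH''$ to $\HH'$ arise by moving the second entry, with either sign, to any position after the first. This gives (2). Any two of these weights are joined by the invertible moves of (W1), and $s_1$ is not needed if their first entries agree. The weights are regular, so each occurs in only one irreducible module. This gives (3).

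The module $\bar\M=\M/\HH\cN$ is a quotient of $\M^-$, so (W3) applies to it. Suppose that $x_2$ has the eigenvalue $\frac32$ on $\bar\M$. Then (R1) for $\M^-$ gives a weight of $\bar\M$ beginning with $(\hf,\frac32,\hf)$, which is impossible. So $s_1=1$ on $\bar\M$, and then $s_i=1$ for all $i<m$. The only possible weight is $(\hf,-\hf,\dots,\frac32-m)$. If $\bar\M\neq0$ then (W1) forces $m=2$. But in that case $x_2=\hf$ on $\M^-$. Hence $\bar\M=0$.
\end{proof}

\subsection{Uniqueness}
\begin{proposition}\label{prop rigid}
If $(\M_\chi)$ and $(\M'_\chi)$ are recursive, then $\M_\chi\cong\M'_\chi$ for all $\chi$.
\end{proposition}
\begin{proof}
We use induction on $\chi=\chi(N)$ and fix a line meeting $\chi$. If $m=1$, then $\M=\M^-$ and the relations force $s_1=1$. So let $m\ge2$.

By Lemma \ref{lem generic} we may regard $\M$ and $\M'$ as lattices in the same $Q$-space. By induction $\cN\cong\cN'$. Thus $\cN'=g\cN$ for an operator $g$, defined over $Q$, that acts by a scalar $g_\xi\in\tilde Q^\times$ where $x_1=\xi+\hf$. If $m$ is odd, we let $g$ act where $x_1=\hf$ by a scalar $g_0\in Q^\times$ that carries $\M/\cN$ to $\M'/\cN'$.

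Let $\q$ be a prime of $\tilde R$ of height one, with valuation $v$. Over $\tilde R_\q$ the lattices decompose according to the weights modulo $\q$. The lattices $g\M$ and $\M'$ both contain $\cN'$. Their quotients by it are equal if $m$ is odd, and are isomorphic torsion modules if $m$ is even. Hence the relative index of $\M$ and $\M'$ on the weight space of $\lambda\bmod\q$ is
\begin{equation}\label{eq index}
\iota(\lambda)=\sum_{\mu\equiv\lambda}v(g_{\mu_1-1/2}),
\end{equation}
where $\mu$ runs over the weights of Lemma \ref{lem generic}(2).

We claim that $v(g_\xi)=v(g_{\xi'})$ for distinct roots with $\xi-\xi'\not\equiv\pm1$. If $\xi\equiv\xi'$, the reflection exchanging them fixes $\q$ and exchanges $g_\xi$ and $g_{\xi'}$. Otherwise we may assume $\xi'\not\equiv0$. Choose a weight $\lambda=(\xi+\hf,\xi'+\hf,\dots)$, with third entry $\xi-\hf$ if $\xi\equiv0$. Then $g_0$ occurs in neither $\iota(\lambda)$ nor $\iota(s_1\lambda)$. By (W1) these two sums are equal and have the same number of terms. The claim follows.

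Suppose first that the part of $\chi$ on our line is not $\{\pm1,0,0\}$. The pairs not covered by the claim are at most $\{\xi,\xi'\}$ and $\{-\xi,-\xi'\}$, and there are none if $k=1$. So $v(g_\xi)$ has a value $e$ independent of $\xi$.

We show that $e$ is even if $\q$ is ramified over $R$, that is, if $\q$ is the mirror of a reflection $w$. The lattices descend to $\tilde R^w$, so $\iota(\lambda)$ is divisible by $2^{r+1}$ in the notation of (W2). If $\q=(\xi-\xi')$ with $\xi'\ne-\xi$, take $\lambda\equiv(\xi+\hf,\xi+\hf,\xi-\hf,\xi-\hf,\dots)$. Then $8$ divides $\iota(\lambda)=4e$. If $\q=(\xi)$, take $\lambda\equiv(\hf,\hf,\dots)$ for $m$ even and $\lambda\equiv(\hf,\hf,-\hf,\dots)$ for $m$ odd. Then $4$ divides $2e$, respectively $2e+2v(g_0)$, and $v(g_0)$ is even.

So the common divisor of the $g_\xi$ is the divisor of some $c\in Q^\times$. Then $(g_\xi/c)_\xi$ is a unit of the ring $R[x_1]$ acting on $\cN$, because this ring is a product of regular local rings. Hence $\cN'=c\cN$, and $\M'=c\M$ by Lemma \ref{lem generic}(4).

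It remains to treat $\{\pm1,0,0\}$, where the weights are $(1,0)$ and $(0,\pm1)$. After scaling, $\M$ and $\M'$ have the same $(0,1)$-weight space. So it suffices to show that this space generates $\M$.

Let $\kappa=1$. A quotient without the weight $(0,1)$ has only the weight $(1,0)$. On it $\tau_1=0$, so $x_2=x_1-1$ commutes with $s_2$ and $2x_2s_2=1$. Since $x_2$ is topologically nilpotent, the quotient is zero.

Let $\kappa=0$ and put $A=\C[[x-1]]\widehat\otimes\M_{\chi-\{\pm1,0,0\}}$. The $(1,0)$-weight space is $A\oplus s_2A$, and the $(0,1)$-weight space $A'$ is a copy of $A$. The operator $\tau_1$ gives maps $A'\to s_2A$ and $s_2A\to A'$. By Lemma \ref{lem generic}(3) and the normality of $R$, each is multiplication by an element of $R$. Their product $1-4\xi_1^2$ is a prime element, so one of the maps is bijective. If the second were, the weight $(1,0)$ would generate $\M$, contrary to (R2). So the first is bijective, and $A'$ generates $\M$.
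\end{proof}

\section{The spectral module}\label{s spec}

The Borel--Moore homology in Theorem \ref{thm spec} is $h(\F)$. That theorem follows from Propositions \ref{prop padic} and \ref{prop rigid} and the next result.

\begin{proposition}
Put $\M_\chi=h(\F)$ if $\chi=\chi(N)$, and $\M_\chi=0$ for all other $\chi$. This family is recursive.
\end{proposition}
\begin{proof}
By the K\"unneth formula we may work with one line. The first member of a $y_z$-stable flag is $0\oplus\ell$, where $\ell\subseteq\ker z$ is a homogeneous one-dimensional subspace. The rest is a flag in $V'=\ell^\perp\oplus N/\ell$. Let $\cZ_1$ be the stack of pairs $(z,\ell)$. It has a map $q$ to $B\mathbb G_m\times\V'$, and by adjunction the restriction of $h(\F)$ to $\HH'$ is $h(q_!\C)$.

The open part of $\cZ_1$ where $\ell$ is anisotropic is empty unless $\kappa=1$ and $\ell$ has degree $0$. In that case it is the product of $B\{\pm1\}$ with the stack $\cZ$ of $\ell^\perp$. So it contributes $\M^-$.

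On the closed part let $\ell$ have degree $\xi$, and put $N''=\ell^\perp/\ell$. Then $\ell\oplus0$ is an isotropic subspace of $V'$ of degree $\xi-\hf$. It is killed by the operator induced by $y_z$, and the corresponding subquotient is $V''=N''\oplus N''$. Hence $q$ factors through the stack $\mathcal Y$ that classifies a point $y'$ of $\V'$, a one-dimensional isotropic subspace of $\ker y'$ of degree $\xi-\hf$, and a lift to $\cZ''$ of the induced point of $\V''$. The direct image of $\C_{\mathcal Y}$ is parabolically induced from $\delta_!\C\boxtimes\F''$, where $\delta$ is the diagonal of $B\mathbb G_m$. By \S\ref{ss geom} it gives the summand $\lambda=\xi+\hf$ of $\cN$.

We compare $\cZ_1$ and $\mathcal Y$ over a point of $B\mathbb G_m\times\cZ''$. Let $A=\C$ if $\xi=\kappa=1$, and $A=0$ otherwise. The two fibers are the quotients of
\[
N''_{2-\xi}\oplus A\qquad\text{and}\qquad V''_{3/2-\xi}\oplus A=N''_{2-\xi}\oplus N''_{1-\xi}\oplus A
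\]
by unipotent groups. Up to a possible central $\mathbb G_a$, which acts trivially, these groups are $N''_{-\xi}$ and $V''_{1/2-\xi}=N''_{1-\xi}\oplus N''_{-\xi}$. Since $y_z$ maps the first summand of $V''$ identically onto the second, the summand $N''_{1-\xi}$ of the latter group acts by translation on the coordinate $N''_{1-\xi}$. So the map to $\mathcal Y$ is a fibration whose fiber is a point, $\mathbb A^1$ or $B\mathbb G_a$, and it sends $\C$ to an even shift of $\C$. Both contributions lie in even degrees, and (R1) follows.

In (R2) we have $\p_2=0$, so $h(\F)$ has the quotient $L(\cO)$, where $\cO=\sG\cdot y_0$ is not open. The part of $\cL$ of weight $(1,0)$ is a local system on all of $\g_1$. So it does not contain $\IC(\cO)$.
\end{proof}

\section{Distinction and perverse cohomology}\label{s quot}

Let $\cO=\cO_\m$. Over $U$, every morphism from $\F$ to a shift of $\IC(\cO)$ factors through the morphism $\alpha$ of \eqref{eq alpha}. Conversely, $\alpha$ extends to such a morphism on $\g_1$, by \eqref{eq parity}. Thus $\m$ is essential if and only if $\alpha$ is non-zero, equivalently surjective, on perverse cohomology. This can be checked near any point of $\cO$.

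\subsection{Proof of Theorem \ref{thm class}}
By Theorem \ref{thm spec} we must find the simple quotients of $h(\F)$. By \eqref{eq parity} and Lemma \ref{lem orb}, this module is filtered by the $h(\C_{\cO_\m})$ with $\m$ even. So every simple quotient is some $L(\cO_\m)$. Fix $\cO=\cO_\m$ and $y\in\cO$.

Taking perverse cohomology maps $h(\F)$ to the $\HH$-module $\Hom({}^pH^*\F,{}^pH^*\cL)$. This module is semisimple, and its $L(\cO)$-isotypic part comes from the summands $\IC(\cO)$ of $\cL$. If $\m$ is essential, the image has a non-zero component there, so $L(\cO)$ is a quotient.

Conversely, let $\psi:h(\F)\to L(\cO)$ be non-zero. By the filtration it factors through $h(\F_U)$. The morphisms from $\F_U$ to shifts of $\IC(\cO)$ are generated by $\alpha$ over $H^*_\sG(\cO)$, and by \eqref{eq parity} every element of this ring comes from $\HH$. Hence $\psi(\alpha)\ne0$.

We claim that for a simple equivariant perverse sheaf $P\ne\IC(\cO)$, every equivariant morphism $\gamma:\F\to P[i]$ vanishes on the stalk at $y$. The sheaves $\C_{\cO'}$ are indecomposable and map non-trivially to shifts of $\cL$. So $\F$ lies in the direct factor of (G3), and we may assume that $P$ occurs in $\cL$. By parity, $P|_\cO$ is a sum of shifted semisimple local systems. If $\gamma_y\ne0$, then $\gamma|_\cO$ is split injective, so $\alpha=\delta\gamma$ over $U$ for some $\delta$. By \eqref{eq parity}, $\delta$ extends to an element of $\HH$. The idempotent of $P$ kills $L(\cO)$, so $\psi(\gamma)=0$ and $\psi(\alpha)=0$. This contradiction proves the claim.

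Choose a smooth equivariant partial compactification $\bar T$ of $T$, proper over $\g_1$, whose boundary $\partial T$ has normal crossings. Let $\K_0$ and $\K_1$ be the direct images of the constant sheaves on $\bar T$ and on the normalization of $\partial T$. Both are semisimple, and the composition $\F\to\K_0\to\K_1$ is zero. Moreover
\begin{equation}\label{eq weights}
{}^pH^i\F\to{}^pH^i\K_0\to{}^pH^i\K_1
\end{equation}
is exact. Indeed, this is clear with $\partial T$ in place of its normalization. Passing to the normalization kills only weights less than $i$, while ${}^pH^i\K_0$ is pure of weight $i$ \cite{Sa}.

The generator of $\F_y$ has a non-zero image $\theta\in H^{2f}(\bar T_y)$, as is seen by pairing with the closure of $\varpi^{-1}(y)$. By the claim, $\theta$ spans the stalk of a direct summand $\C_\cO[-2f]$ of $\K_0|_U$. The map from this summand to $\K_1$ is zero at $y$, so it is zero on perverse cohomology. By \eqref{eq weights}, the projection of $\F|_U$ to the summand is non-zero on perverse cohomology. It is a multiple of $\alpha$, so $\m$ is essential. \qed

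\subsection{Open multi-sets are essential}
Let $d=\dim\sG/\sK$. The inclusion $\sZ\subseteq T$ gives a Gysin map $\C_\sZ\to\F[2d]$. Its composition with $\alpha$ is the restriction to $\sZ\cap\cO$ followed by the Gysin map into $\cO$. Apply $\mu_\sZ$. By Lemma \ref{lem orb} the intersection is clean, so we obtain maps
\[
\C_{T^*_\sZ\g_1}\to\mu_\sZ\F[2d]\to\C_{\fC_\m}
\]
over $U$, whose composition is the restriction. The middle term is supported on $\fC$, so the first map factors through $\C_\fC$. Near an interior point of $\fC_\m$ the map $\mu_\sZ(\alpha)$ is therefore split surjective. As $\mu_\sZ$ is exact, $\alpha$ is non-zero on perverse cohomology. \qed

\subsection{Saturated multi-sets are open}
A superscript $z$ denotes the centralizer of $z$. Let $\mathfrak e=\kk_{-1}\oplus\p_{-1}$. For any $(z,a)\in\fC$, say in $\fC_{\m'}$, let
\[
S(z,a)=\{(\zeta,b)\in\p_2\times\mathfrak e:\ a\zeta=[z,b],\quad ba+(ba)^*=0\}.
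\]
The first equation can be solved for $b$ if and only if $\zeta$ is orthogonal to the image of the map $\mathfrak e^z\to\p_{-2}^z$, $b\mapsto ba+(ba)^*$. It also implies that $ba+(ba)^*\in\p_{-2}^z$. Therefore
\[
\dim S(z,a)\ge\dim\p_2+\dim\mathfrak e^z-2\dim\p_{-2}^z,
\]
with equality if that map is onto. The maps $\operatorname{ad}z:\p_{-1}\to\kk_1$ and $\operatorname{ad}z:\kk_{-1}\to\p_1$ are transposes up to sign, so $\dim\p_{-1}^z-\dim\kk_{-1}^z$ does not depend on $z$. Since
\begin{equation}\label{eq dim}
\dim\fC_{\m'}=\dim\p_2-\dim\p_{-2}^z+\dim\kk_{-1}^z,
\end{equation}
the lower bound is $2\dim\fC_{\m'}$ plus a constant. If $\m$ is saturated, equality holds at some point of $\fC_\m$. As $\dim S$ is upper semicontinuous, every stratum whose closure contains that point has dimension at most $\dim\fC_\m$. The boundaries of these strata cannot cover a neighborhood of the point in $\fC_\m$, so $\m$ is open. \qed

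\begin{example}\label{ex special}
On a special line let
\[
\m=[-\tfrac92,\tfrac12]+[-\tfrac52,\tfrac52]+[-\tfrac12,\tfrac92]+[-\tfrac32,\tfrac32]+[-\tfrac72,\tfrac72].
\]
The first segment precedes the second and no segment lies between them, so $\m$ is not saturated. Exactly four orbits contain $z$ in their closure; they arise by re-pairing the ends of the first three segments. On them $\dim\p^z_{-2}=\dim\kk^z_{-1}$, with the values $2,1,1,0$. By \eqref{eq dim}, $\m$ is open, and so $\pi(\m)$ is distinguished.
\end{example}

\section{A poset with signs}\label{s poset}

\subsection{The setting}
Let $W$ have a basis $w_i$, $i\in\Pi$, and a non-degenerate form such that $\langle w_i,w_j\rangle\ne0$ exactly when $j=i^*$, where $*$ is an involution of $\Pi$. Each $i$ has a degree $t_i$, and $t_i+t_{i^*}$ is even. There are two cases.
\begin{itemize}
\item Case I: the $t_i$ lie in $\Z$ and the form is alternating.
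\item Case II: the $t_i$ lie in $\hf+\Z$ and the form is symmetric.
\end{itemize}
The \emph{sign} of $i$ is $(-1)^{\lfloor t_i\rfloor}$. The involution preserves signs in Case I and reverses them in Case II. Write $W=W^+\oplus W^-$. An operator is \emph{even} or \emph{odd} according as it preserves or exchanges these summands.

Put $u_i=-t_{i^*}$. Elements of opposite signs differ in both $t$ and $u$. Write $i<j$ if $t_i<t_j$ and $u_i<u_j$. Let $\bb$ be the algebra preserving the filtration $W_{t\ge r}$. Its adjoint $\bb^*$ preserves the filtration $W_{u\ge r}$. Let $\uu$ be spanned by the matrix units $w_i\mapsto w_j$ with $i<j$, so that $\uu^\perp=\bb+\bb^*$ for the trace form. Let $\n$ be the space of self-adjoint elements of $\uu$.

For $C\subseteq\Pi$ let $W_C$ be the span of the $w_i$ with $i\in C$, and let $x_C$ be the $C\times C$ submatrix of $x$. If $C$ is convex, then $x\mapsto x_C$ is multiplicative on $\uu$. Fix a generic $a\in\n^\od$. A $*$-stable convex set $C$ is \emph{saturated} if every element of $\n^\ev_C$ is $(ba+ab^*)_C$ for some $b\in\uu^\od$.

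\subsection{Obstructions of rank one}
In this subsection we work on a convex set and omit it from the notation. An \emph{obstruction} of sign $\pm$ is an operator $\zeta\in\End(W^\pm)$ with $a\zeta,\zeta a\in\uu^\perp$. It defines a linear form on $\uu$ that kills $\uu a+a\uu$, and it is \emph{trivial} if this form is zero. Write
\begin{equation}\label{eq obs}
a\zeta=\phi_1-\phi_2,\qquad\zeta a=\psi_1-\psi_2,\qquad\phi_1,\psi_1\in\bb^*,\quad\phi_2,\psi_2\in\bb,
\end{equation}
with $\phi_i:W^\pm\to W^\mp$ and $\psi_i:W^\mp\to W^\pm$. Then $c=\phi_1a-a\psi_1=\phi_2a-a\psi_2$ lies in $\uu\cap\End(W^\mp)$. The \emph{quadrant} of a non-zero vector is the smallest set $\{u\ge r,\,t\ge r'\}$ containing its support. That of a linear form is the smallest set $\{u\le r,\,t\le r'\}$ containing its support.

\begin{lemma}\label{lem rank one}
If $c\in\uu a+a\uu$, then $\zeta$ is a sum of obstructions $\zeta'=v\otimes\varphi$ of the same sign, each of one of the following types:
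\begin{enumerate}
\item $av=0$, and $\varphi a$ vanishes on the quadrant of $v$;
\item $\varphi a=0$, and $av$ has no component in the quadrant of $\varphi$;
\item $a\zeta'$ and $\zeta'a$ lie in $\bb$;
\item $a\zeta'$ and $\zeta'a$ lie in $\bb^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Say that the sign is $+$. Subtracting elements of $\uu$ from the $\phi_i$ and the $\psi_i$, we may assume that $\phi_ia=a\psi_i$. Then $\psi_1$ and $\psi_2$ restrict to one map from $\ker a\cap W^-$ to $\ker a\cap W^+$, and this map preserves both filtrations. Write it as $\sum v\otimes\xi_v$, where $v$ runs over a basis of the target adapted to both filtrations.

If $v$ has quadrant $\{u\ge r,\,t\ge r'\}$, then $\xi_v$ has extensions $\xi_1$ and $\xi_2$ to $W^-$ that vanish on $\{u>r\}$ and on $\{t>r'\}$ respectively. Write $\xi_1-\xi_2=\varphi a$. Then $v\otimes\varphi$ is an obstruction of type (1). Subtract it from $\zeta$, and subtract $v\otimes\xi_i$ from $\psi_i$. After doing so for all $v$, the $\psi_i$ vanish on $\ker a$. Dually, by subtracting obstructions of type (2), we arrange that the $\phi_i$ take values in the image of $a$.

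Now there is $\zeta_1$ with $\zeta_1a=\psi_1$ and $a\zeta_1=\phi_1$. So $\zeta_1$ satisfies (4) and $\zeta-\zeta_1$ satisfies (3). For the relevant filtration $W_\bullet$, each of these conditions says that the operator maps $aW_\bullet$ to $W_\bullet$ and $W_\bullet$ to $a^{-1}W_\bullet$. Choosing bases adapted to the two filtrations of the source and of the target, we write it as a sum of rank one operators with the same property.
\end{proof}

\begin{proposition}\label{prop drop}
If $\Pi$ is not saturated, there are a $*$-stable convex set $\Pi'$, a subset $C$, and $x\in\n$ such that $\rk x_C>\rk a_C$, where $C$ has one of the following forms:
\begin{enumerate}
\item[(a)] $C=\{i\in\Pi':r\le t_i\le r'\}$;
\item[(b)] $C=\{i\in\Pi':u_i\ge r,\ t_i\ge r',\ u_i+t_i>0\}$;
\item[(c)] $C=\{i\in\Pi':u_i\ge r,\ t_i\ge r'\}$, we are in Case I, and $\ker a_C$ lies in $W^+$ or in $W^-$.
\end{enumerate}
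\end{proposition}
\begin{proof}
We use the following fact repeatedly. If $a_Cv=0$, $\varphi a_C=0$ and $\varphi(x_Cv)\ne0$, then adding a small multiple of $x$ to $a$ raises the rank on $C$. Since $a$ is generic, this cannot happen for $x\in\n^\od$.

Let $\Pi'$ be a minimal $*$-stable convex set that is not saturated, and work on it. Call an obstruction \emph{effective} if it is non-zero on $\n$. There is one, since $\Pi'$ is not saturated. For a minimal element $j$ the set $\Pi'\setminus\{j,j^*\}$ is saturated. So every effective obstruction is non-zero on a matrix unit of $\uu$ with source $w_j$ or target $w_{j^*}$. In particular
\begin{equation}\label{eq involve}
v_j\ne0\quad\text{or}\quad\varphi(w_{j^*})\ne0\qquad\text{if $v\otimes\varphi$ is effective and $j$ is minimal.}
\end{equation}
An effective obstruction of type (3) gives (a), where $r$ is the least degree in the support of $v$ and $r'$ is the greatest degree in the support of $\varphi$.

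\emph{Case I.} There is a self-adjoint effective obstruction $\zeta$, say of sign $+$. By the above, all minimal and maximal elements have sign $+$, and no obstruction of sign $-$ is effective. In \eqref{eq obs} we may take $\psi_1=-\phi_2^*$ and $\psi_2=-\phi_1^*$. Then $c$ is self-adjoint, so it lies in $\uu a+a\uu$. Lemma \ref{lem rank one} gives an effective $v\otimes\varphi$. After passing to the adjoint if necessary, its type is (1) or (3).

In type (1) let $C$ be the quadrant of $v$. To obtain (c) we show that $\ker a_C\subseteq W^+$. Let $v'\in\ker a_C\cap W^-$. Then $\varphi(xv')=0$ and $\langle v,xv'\rangle=0$ for all $x\in\n^\od$. The entries of $x$ from $W^-$ to $W^+$ are independent. If $v'\neq0$, an element of its support lies below a maximal element $j^*$, and we get $\varphi(w_{j^*})=0=v_j$. This contradicts \eqref{eq involve}.

\emph{Case II.} Here every non-trivial obstruction is effective, and by taking adjoints we see that both signs occur. Let $\Pi_0$ be the set of elements of least degree, say of sign $+$, and let $\Pi_1=\Pi'\setminus\Pi_0$. Removing minimal or maximal elements of one sign does not affect the obstructions of the other sign. So $\Pi_1$ has a non-trivial obstruction of sign $-$. It has none of sign $+$, because $\Pi_1\setminus\Pi_0^*$ is saturated. Lemma \ref{lem rank one} therefore applies on $\Pi_1$ and gives an effective $v\otimes\varphi$.

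By \eqref{eq involve}, the support of $\varphi$ meets $\Pi_0^*$, where $u$ is greatest. Hence type (2) implies type (3), and type (4) implies type (1). In type (1) we have $\langle v,xv\rangle=0$ for $x\in\n^\od$. If $u_i+t_i<0$, then $i<i^*$ and the matrix unit $w_i\mapsto w_{i^*}$ lies in $\n^\od$, so $v_i=0$. Since $u_i+t_i$ is never zero, we obtain (b).
\end{proof}

\section{Distinction off the special lines}\label{s nec}

We finish the proof of Theorem \ref{thm expl}. By the K\"unneth formula we may assume that $\m$ lies on one line $\pm\tau+\Z$, which is not special. If $2\tau\notin\Z$, replacing $\tau$ by a large integer changes none of the varieties involved. So we assume that $2\tau\in\Z$ and that $\m$ is essential, and we show that $\m$ is saturated.

\subsection{A matrix model}
Index the segments of $\m$ by $\Pi$ and write them as $[\hf-t_i,\,t_{i^*}-\hf]$, where $*$ has no fixed points. This puts us in the setting of \S\ref{s poset}. We enlarge $\Pi$ by pairs with $t_i+t_{i^*}=0$, which stand for empty segments. For each original basis vector $w$ of degree $t<0$, add vectors $p_s$ for $t<s\le-t$ and $q_s$ for $t\le s<-t$, of degree $s$, and let $*$ pair $p_s$ with $q_{-s}$. Put $p_t=w$.

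The matrix units $w_i\mapsto w_j$ with $u_j>t_i$ span an ideal of $\uu$, which contains all the units of $\uu$ that involve a new vector. The remaining units correspond to linked segments. The odd and even parts of the quotient are the operators of degree $-1$ and $-2$ on $N$ that commute with $z$. This identification respects products of odd elements, and it respects adjoints up to a sign on the odd part. So it suffices to prove that $\Pi$ is saturated.

Let $\fB$ be the space of tensors in $W\otimes W$ that are alternating in Case I and symmetric in Case II. It is graded by the \emph{level} $t_i+t_j$. Let $\fB^\ev$ be its part of even level and $\fB_0$ its part of non-negative level. The inverse $\beta$ of the form lies in both. Let $B=\bb^\times$ and let $B^\ev$ be its subgroup of even elements. Put
\[
T_1=B\times^{B^\ev}\fB^\ev,\qquad T_0=B\times^{B^\ev}\fB_0^\ev .
\]
Let $\F_1$ and $\F_0$ be the direct images with proper support on $\fB$ of the constant sheaves on $T_1$ and $T_0$.

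The map $b\mapsto(1+b)B^\ev$ identifies $\bb^\od$ with $B/B^\ev$. As $(1+b)^{-1}=(1-b^2)^{-1}(1-b)$, the fiber of $T_1$ over $\gamma\in\fB^\ev$ is the vector space
\begin{equation}\label{eq fiber}
\{b\in\bb^\od:b\gamma+\gamma\,{}^tb=0\}.
\end{equation}
So \eqref{eq alpha} has analogues $\alpha_0$ and $\alpha_1$ for the orbit of $\beta$.

\begin{lemma}
The morphism $\alpha_0$ is non-zero on perverse cohomology.
\end{lemma}
\begin{proof}
Let $\epsilon$ act by $\pm1$ on $W^\pm$. For an invertible $\gamma\in\fB_0$ with components $\gamma_l$ of level $l$, put $\gamma(y)=\epsilon\sum\gamma_ly^l:W^*[y]\to W[y]$. Then ${}^t\gamma(-y)=-\gamma(y)$. Give $w_i$ the degree $\hf-t_i$. The cokernel $V_\gamma$ of $\gamma(y)$, with the symmetric form $\operatorname{Res}{}^tv(-y)\gamma(y)^{-1}v'(y)$, is a point of $\V$. If $\gamma$ is even, the cokernel over $\C[z]$, $z=y^2$, lifts it to $\cZ$. For $\gamma=\beta$ we recover $\m$.

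The normal space to the orbit of $V_\gamma$ is the part of $\Ext^1_{\C[y]}(V_\gamma,V_\gamma)$ compatible with the grading and the form. Computing it from the presentation gives $\fB_0/\bb\cdot\gamma$. The same holds over $\C[z]$. So the maps from the invertible elements of $\fB_0$ to $\V$, and from those of $\fB_0^\ev$ to $\cZ$, are smooth.

Thus the pull-back $T'$ of $T$ is smooth, and the map $T_0\to T'$ is transverse to the preimage of every orbit. Its trace map goes from a shift of $\F_0$ to the pull-back of $\F$. By transversality it induces on stalks the trace maps between the fibers. Every orbit contains a monomial $\gamma$, and this $\gamma$ is even if and only if all Jordan blocks of $V_\gamma$ have even size. So the two fibers are both empty or both affine spaces, and the trace map is an isomorphism.
\end{proof}

\begin{lemma}\label{lem alpha1}
The morphism $\alpha_1$ is non-zero on perverse cohomology.
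\end{lemma}
\begin{proof}
Let $a_0\in\fB^*$ be the form that pairs $p_s$ with $q_{-1-s}$ for $t\le s<-t$, in each of the added families, and has no other entries. It is supported on level $-1$. The operator $e=a_0\beta_0$ on $W^*$ lowers $t$ by one, and each of its Jordan blocks is centered at a degree at least $-\hf$. By the representation theory of $\mathfrak{sl}_2$, the operator $e\otimes1-1\otimes e$ is surjective onto each level $\le-2$. Hence the following holds for $\gamma=\beta$, and so for all $\gamma\in\fB_0$ near $\beta$:
\begin{quote}
$(\dagger)$ Let $d\ge1$, and let $h$ run over the forms on $W$ of level $-d$ whose symmetry is opposite to that of $a_0$. With $b=\gamma_0h$, the forms $a_0b+{}^tb\,a_0$ exhaust the part of $\fB^*$ of level $-d-1$.
\end{quote}

The pull-back $\tilde a_0$ of $a_0$ to the vector bundle $T_1\to B/B^\ev$ is linear on the fibers and vanishes on $T_0$. So it is a section $\sigma$ of $(T_1/T_0)^*$. Restrict $\sigma$ to a non-empty fiber of $T_0\to\fB_0$ over a point $\gamma$ near $\beta$. After translating by an element of $1+\bb^\od$ we may assume that $\gamma$ is even. This leaves $\gamma_0$ unchanged and alters $a_0$ only in levels below $-1$. In the coordinates \eqref{eq fiber}, the component of $\sigma$ of level $-d-1$ is
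\[
a_0b_d+{}^tb_d\,a_0+(\text{a function of the }b_{d'}\text{ with }d'<d),
\]
where $d$ is odd and $b_d$ is the part of $b$ of degree $d$. The space \eqref{eq fiber} contains $\gamma h$, whose lowest term is $\gamma_0h$. By $(\dagger)$, $\sigma$ is a submersion on the fiber and its zero locus there is an affine space. The same formula shows that $\sigma$ is transverse to zero on all of $B/B^\ev$.

It follows that $\tilde a_0$ is a Morse--Bott function with critical locus $T_c=T_0\cap\{\sigma=0\}$. The map $\phi_{\tilde a_0}\C_{T_1}\to\C_{T_0}$ is the Gysin map of $T_c\subseteq T_0$. Its direct image factors through $\phi_{a_0}\F_1\to\phi_{a_0}\F_0=\F_0$. By the description of the fibers, this direct image is an isomorphism near $\beta$. So $\phi_{a_0}(\alpha_1)$ is the composition of a split surjection with $\alpha_0$, and the lemma follows from the exactness of $\phi_{a_0}$.
\end{proof}

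\subsection{Isotropic cycles}
Let $\mathfrak o$ be the Lie algebra of the isometry group $\mathsf O$ of $W$, so that $\n=(\bb+\mathfrak o)^\perp$. Put $\mathfrak t=\bb^\od+\mathfrak o^\od$. On $\bb^\od\times\mathfrak o^\od\times\End(W)^\od$ consider
\[
\Psi(b,b',x')=(1+b')x'(1+b),\qquad \mathsf q=\tr\Psi=\tr\bigl((b+b')x'\bigr).
\]
The quadratic form $\mathsf q$ has rank $2\dim\mathfrak t$, and its radical contains $(0,0,a)$.

\begin{lemma}\label{lem cycle}
Let $D$ be a closed subvariety of $\{\mathsf q=0\}$ that is stable under scaling of $x'$. Suppose that $D$ contains $(0,0,a)$ and is smooth there, of codimension $\dim\mathfrak t$ in the ambient space. Then $\n\subseteq\overline{\Psi(D)}$.
\end{lemma}
\begin{proof}
The pull-back of $T_1$ under the smooth map $\GL(W)\to\fB$, $g\mapsto g\beta\,{}^tg$, is
\[
\{(\epsilon_1,\epsilon_2,g):\epsilon_1g=g\epsilon_2\},
\]
where $\epsilon_1$ and $\epsilon_2$ run over the conjugates of $\epsilon$ under $B$ and under $\mathsf O$. Allowing all $g\in\End(W)$ gives a vector bundle over the pairs $(\epsilon_1,\epsilon_2)$. It defines a conic $B\times\mathsf O$-equivariant complex $\F_2$ on $\End(W)$ that extends the pull-back of $\F_1$. Up to a shift, $\F_2$ is the Fourier--Sato transform of the direct image with proper support of the constant sheaf on the annihilator bundle
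\[
T^\vee=\{(\epsilon_1,\epsilon_2,x):x\epsilon_1=-\epsilon_2x\}.
\]
Where $1+b'$ is invertible, the formulas $\epsilon_1=(1+b)^{-1}\epsilon(1+b)$, $\epsilon_2=(1+b')\epsilon(1+b')^{-1}$ and $x=\Psi(b,b',x')$ give a chart of $T^\vee$. Let $\bar D$ be the closure in $T^\vee$ of the part of $D$ in this chart. Let $\K$ be the transform of the direct image of $\C_{\bar D}$, so that restriction gives a map $\F_2\to\K$.

On the stalks at $1$ this map is the restriction $H_c^*(\{\re\tr x\ge0\})\to H_c^*(\bar D)$. Choose a real affine subspace through $(0,0,a)$, of dimension $2\dim\mathfrak t$, on which $\re\mathsf q$ is negative definite. It meets $\{\re\mathsf q\ge0\}$ only at that point, and it is transverse to $D$ there. Its Thom class shows that the restriction is non-zero.

The complex $\mu_1\F_2$ is supported on $\n$. By Lemma \ref{lem alpha1} it has a map to a shift of $\C_\n$ that is surjective on perverse cohomology, and hence on the costalk at a generic $x\in\n$. This map is bijective on $H_c^*$. So the costalk of $\mu_1\F_2$ at $x$ surjects onto $H^*_c(\mu_1\F_2)$, which is the stalk of $\F_2$ at $1$. It follows that $x$ lies in the support of $\mu_1\K$.

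Finally, the trace vanishes on $\bar D$, so the conic complex $\K$ is invariant under translation by scalars. Hence $\mu_1\K$ is the Fourier--Sato transform of $\K$, and its support lies in $\overline{\Psi(D)}$.
\end{proof}

\subsection{End of the proof}
Suppose that $\Pi$ is not saturated, and take $\Pi'$, $C$ and $x$ from Proposition \ref{prop drop}. We construct $D$ with $x\notin\overline{\Psi(D)}$, contradicting Lemma \ref{lem cycle}.

\subsubsection{}\label{sss stable}
Let $I_0$ and $J_0=I_0^*$ be the upper set and the lower set generated by $\Pi'$, so that $I_0\cap J_0=\Pi'$. Define an upper set $I$ and a lower set $J$ as follows.
\begin{itemize}
\item In (a), $I=I_0\cap\{t\ge r\}$ and $J=J_0\cap\{t\le r'\}$.
\item In (b), $I=I_0\cap\{u\ge r,\ t\ge r',\ u+t>0\}$ and $J=J_0$.
\item In (c), $I=I_0$ and $J=J_0$.
\end{itemize}
We claim that if $\lambda=b+b'$ lies in $\Hom(W_J,W_I)$, then $b$ and $b'$ preserve $W_I$ and $W_{\Pi\setminus J}$. It suffices to check each matrix unit $w_j\mapsto w_i$ occurring in $b$. We have $t_i>t_j$, and there is nothing to prove if $j<i$. Otherwise the unit does not occur in $b^*$. As $b+b^*=\lambda+\lambda^*$, either $(i,j)\in I\times J$, which is harmless, or $(j^*,i^*)\in I\times J$. In the latter case $i\in I_0$ and $j\in J_0$, and in (b) also $j\notin I$. So $j\in I$ implies $i\in I$, and $i\in J$ implies $j\in J$. This proves the claim.

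\subsubsection{The forms (a) and (b)}
Here $I\cap J=C$. Let $\Lambda=\Hom(W_J,W_I)\cap\mathfrak t$ and
\[
D=\{(b,b',x'):b+b'\in\Lambda,\ x'\perp\Lambda\}.
\]
This linear space satisfies the hypotheses of Lemma \ref{lem cycle}. On $D$ the block $W_I\to W_J$ of $x'$ agrees with that of an element of $\n^\od$, so its rank is at most $\rk a_C$. By \S\ref{sss stable} the same bound holds on $\Psi(D)$. It fails for $x$.

\subsubsection{The form (c)}
Say that $\ker a_C\subseteq W^+$, and let $k+1$ be its dimension. For $0\ne v\in W_C^+$ let $\Lambda_v$ be the space of odd $\lambda\in\Hom(W_J,W_I)$ such that $\lambda_{\Pi'}$ has image in $\C v$. Put
\[
D_v=\{(b,b',x'):b+b'\in\Lambda_v,\ x'\perp\Lambda_v\}.
\]
Then $\mathsf q$ vanishes on $D_v$. The codimension of $D_v$ is $\dim\mathfrak t+r_v$, where $r_v$ is the codimension in $\n^\od$ of $\{a':a'_Cv=0\}$.

Take a point of $D_v$. By \S\ref{sss stable} we may restrict all operators to $\Pi'$, and we do so in this paragraph. We have $x'v=0$, so $\Psi(b,b',x')$ kills $\bar v=(1+b)^{-1}v$. We claim that $\bar v\in W_C$. Let $U_l$ be the span of $v,bv,\dots,b^lv$. We show by induction that $U_l\perp v$. The operator $b+b^*$ maps $v^\perp$ to $\C v$. So if $U_{l-1}\perp v$, then $b^{*j}v\equiv(-b)^jv$ modulo $U_{j-1}$ for $j\le l$. If $l$ is odd, then $\langle v,b^lv\rangle=0$ because $W^+\perp W^-$. If $l=2j$, then $\langle v,b^lv\rangle=\langle b^{*j}v,b^jv\rangle$ is a combination of $\langle b^jv,b^jv\rangle=0$ and of the numbers $\langle b^{*i}v,b^jv\rangle=\langle v,b^{i+j}v\rangle=0$ with $i<j$. This completes the induction. Thus $U_l$ is also spanned by the $b^{*j}v$. Since $b$ preserves the filtration by $t$ and $b^*$ the filtration by $u$, we get $U_l\subseteq W_C$, which proves the claim.

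Consider the pairs $(a',[v])$ with $a'\in\n^\od$ of maximal rank on $C$ and $a'_Cv=0$. They form a $\mathbb P^k$-bundle over an open subset of $\n^\od$. Choose a smooth locally closed dense subset $\mathsf P$ of its image in $\mathbb P(W_C^+)$ on which $r_v$ is constant. Then $\dim\mathsf P=r_v+k$. As $a$ is generic, $\mathsf P$ contains a dense open part of $\mathbb P(\ker a_C)$. The $D_v$ form a vector bundle $\tilde D$ over $\mathsf P$, and $[\bar v]$ defines a morphism $\tilde D\to\mathbb P(W_C)$.

Let $Y\subseteq W_C$ be a generic subspace of codimension $k$. Then $Y\cap\ker x_C=0$, and $Y\cap\ker a_C$ is a single point of $\mathsf P$. By Bertini's theorem, the locus $\tilde D_Y$ where $\bar v\in Y$ is smooth of codimension $k$ in $\tilde D$. Let $D$ be the closure of its image under the map that forgets $v$.

If the images of points of $\tilde D_Y$ tend to $(0,0,a)$, then $[v]$ tends to the point $Y\cap\ker a_C$. So the map is proper over a neighborhood of $(0,0,a)$, and its fiber there is one point. It is an immersion at that point, since a variation of $v$ alone stays in $Y\cap\ker a_C$. Hence $D$ is smooth of codimension $\dim\mathfrak t$ at $(0,0,a)$, and Lemma \ref{lem cycle} applies. For every element of $\overline{\Psi(D)}$, the $\Pi'\times\Pi'$ submatrix kills a non-zero vector of $Y$. This is not so for $x$.

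This contradiction shows that $\Pi$ is saturated, and completes the proof of Theorem \ref{thm expl}. \qed

\end{document}
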